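\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathfrak e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The $L^1\to L^\infty$ dispersive estimate for the Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Benjamin-Ono solutions without solitons satisfy the $L^1\to L^\infty$ estimate of the linear flow, for all time and with a universal constant. The data may be arbitrarily large, and no weights are needed. For general integrable data we obtain a scale invariant bound up to the time when solitons emerge. If there are finitely many solitons, the linear decay rate persists once they are subtracted. We also show that in this last case the constant cannot be controlled by the $L^1$ norm alone.
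\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is concerned with pointwise decay for real solutions of the Benjamin-Ono equation
\begin{equation}\label{bo}
u_t-\partial_x|D|u+\partial_x(u^2)=0,\qquad u(0)=u_0 .
\end{equation}
Here $D=-i\partial_x$, $|D|=H\partial_x$, and $H$ is the Hilbert transform. The substitution $\phi(t,x)=2u(t,-x)$ gives the normalization of \cite{IT}. In ours, radiation moves to the left and the solitons
\[
Q_\kappa(x-y-2\kappa t),\qquad Q_\kappa(x)=\frac{4\kappa}{1+4\kappa^2x^2},\qquad \kappa>0,
\]
move to the right. The equation is globally well-posed in $L^2$ \cite{IK}, and indeed in $H^s$ for $s>-\frac12$ \cite{KLV}. The scaling $u\to\lambda u(\lambda^2t,\lambda x)$ preserves the $L^1$ norm.

The equation is completely integrable \cite{BK,N}. If $\Pi$ is the projection to the space $L^2_+$ of functions with nonnegative frequencies, the Lax operator is
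\[
L_uf=Df-\Pi(uf),\qquad f\in H^1_+=H^1\cap L^2_+.
\]
Its spectrum is conserved, and each negative eigenvalue $-\kappa$ corresponds to a soliton $Q_\kappa$.

The starting point of this work is a theorem of Ifrim and Tataru \cite{IT}. They showed that if $\|\la x\ra u_0\|_{L^2}\le\epsilon\ll1$, then
\begin{equation}\label{IT}
|u|+|Hu|\lesssim\epsilon\, t^{-\frac12}\la x_+t^{-\frac12}\ra^{-\frac12},\qquad 1\le t\le e^{c/\epsilon},
\end{equation}
and conjectured that at later times such a solution is dispersive up to at most one soliton.

Since then G\'erard \cite{G} has found an explicit formula for the flow. With it, Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution in $H^1$ for regular localized data. Pan and Tian \cite{PT,PT2} treated rougher and less localized data, and Frank and Read \cite{FR} proved a modified resolution for all $L^2$ data; see also \cite{BKV}. These results give convergence in Sobolev norms, without a rate. For a class of rational data, pointwise asymptotics in the region $|x|\lesssim t^{1/2}$ are found in \cite{GGM2}.

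Here we ask whether the linear $L^1\to L^\infty$ estimate itself holds for \eqref{bo}. The answer is that solitons are the only obstruction.

\begin{theorem}\label{t:main}
There is a universal constant $C$ such that, if $u_0\in L^1\cap L^2$ and $L_{u_0}$ has no negative eigenvalue, then
\begin{equation}\label{main}
\|u(t)\|_{L^\infty}+\|Hu(t)\|_{L^\infty}\le C|t|^{-\frac12}\|u_0\|_{L^1},\qquad t\ne0 .
\end{equation}
\end{theorem}

The hypothesis holds for instance if $u_0\le0$. It is also necessary, since
\begin{equation}\label{nec}
\|u(t)\|_{L^\infty}\ge-\inf\spec L_{u(t)}=-\inf\spec L_{u_0}.
\end{equation}
The $L^2$ norm serves only to define the flow. For comparison, decay estimates which are linear in a Lebesgue norm of the data are proved for the mass-critical NLS in \cite{FKVZ}, with constants depending on the mass. Dispersive decay for the related Calogero-Moser models is studied in \cite{KLMV}.

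Theorem~\ref{t:main} is the limiting case of a bound for all integrable data. It involves the conserved quantity used in \cite{KLV},
\[
\beta(\kappa)=\la(L_{u_0}+\kappa)^{-1}\Pi u_0,\Pi u_0\ra .
\]

\begin{theorem}\label{t:gen}
Let $u_0\in L^1\cap L^2$ and $\kappa>-\inf\spec L_{u_0}$. Then, with a universal constant $C$,
\[
\|u(t)\|_{L^\infty}+\|Hu(t)\|_{L^\infty}\le C\big(\|u_0\|_{L^1}+\beta(\kappa)\big)\big(|t|^{-\frac12}+\kappa\big),\qquad t\neq0.
\]
\end{theorem}

This gives linear decay for $|t|\le\kappa^{-2}$, which by \eqref{nec} is the correct time scale. The proof also gives spatial information, so that \eqref{IT} is recovered in a stronger form.

\begin{corollary}\label{c:IT}
If $\|\la x\ra u_0\|_{L^2}\le\epsilon\ll1$, then $L_{u_0}$ has at most one negative eigenvalue, and
\[
|u|+|Hu|\lesssim\epsilon\,t^{-\frac12}\big(\la x_+t^{-\frac12}\ra^{-1}+\la x_+\ra^{-\frac12}\big),\qquad 1\le t\le e^{c/\epsilon}.
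\]
\end{corollary}

To go past the time $\kappa^{-2}$, the solitons must be subtracted.

\begin{theorem}\label{t:sol}
Let $u_0\in L^1\cap L^2$, and assume that $L_{u_0}$ has finitely many negative eigenvalues $-\kappa_1<\dots<-\kappa_N$. Then there are $y_j\in\R$ such that $Q=\sum_jQ_{\kappa_j}(x-y_j-2\kappa_jt)$ satisfies
\[
\|(u-Q)(t)\|_{L^\infty}+\|H(u-Q)(t)\|_{L^\infty}\le C(u_0)|t|^{-\frac12},\qquad t\neq0 .
\]
\end{theorem}

In particular, the dichotomy conjectured in \cite{IT} holds with the linear decay rate. One might hope that the constant in \eqref{main} grows sublinearly for large data, or that $C(u_0)$ above is controlled by $\|u_0\|_{L^1}$. Neither is the case.

\begin{theorem}\label{t:sharp}
a) For each $M>0$ there is $u_0\in C_0^\infty$ with $u_0\le0$, $\|u_0\|_{L^1}\le M$ and $\liminf_{t\to\infty}t^{1/2}\|u(t)\|_{L^\infty}\gtrsim M$.

b) For all $\epsilon,K>0$ there is $u_0\in C_0^\infty$ with $\|u_0\|_{L^1}+\|u_0\|_{L^2}\le\epsilon$ such that, for every finite sum of solitons $Q$, we have $\liminf_{t\to\infty}t^{1/2}\|(u-Q)(t)\|_{L^\infty}\ge K$.
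\end{theorem}

We do not know whether, with $Q$ replaced by an exact multisoliton, the constant in Theorem~\ref{t:sol} can be made to depend only on $\|u_0\|_{L^1}$ and $N$.

The proof of Theorem~\ref{t:gen} uses the explicit formula to view $\Pi u(\frac12,0)$ as a function of $u_0$. We switch $u_0$ on from left to right, roughly one wavelength at a time. Each increment is the integral of the new piece of $u_0$ against a product of two generalized eigenfunctions. The key fact is that, at the right edge of the support of the potential, these functions obey universal bounds, however large the potential is further to the left.

This layer stripping is modeled on the nonlinear Riemann-Lebesgue inequality for Dirac operators, see \cite{TT}. There it is a matter of ordinary differential equations, while $L_u$ is nonlocal. To handle concentration of $u_0$ below the wavelength we use the Miura transformation of Bock and Kruskal \cite{BK}, in the form of a ground state representation; compare \cite{KPST} for Schr\"odinger operators. Theorem~\ref{t:sol} follows by a binary Darboux transformation, a classical device \cite{MS} whose properties we verify directly.

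\section{Notations and the Lax operator}

Implicit constants are universal unless otherwise stated. Potentials are real. We set $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\la f,g\ra=\int f\bar g\,dx$, $\|f\|=\|f\|_{L^2}$, $\Pi_-=1-\Pi$ and $x_\pm=\max(\pm x,0)$. Functions with one-sided spectrum are identified with their holomorphic extensions. Since $2\Pi u=u+iHu$, it suffices to bound $\Pi u$. If $L_u+\lambda\ge0$ we write
\[
\|f\|_{u,\lambda}^2=\la(L_u+\lambda)f,f\ra .
\]

\subsubsection*{The local Dirichlet integral} As in \cite{RS}, we use
\[
\Gamma(f)(y)=\frac1{2\pi}\int\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dx=\Re(\bar f|D|f)(y)-\tfrac12(|D||f|^2)(y).
\]
We have $\int\Gamma(f)=\la|D|f,f\ra$, $\Gamma(fg)\le2\|f\|_{L^\infty}^2\Gamma(g)+2|g|^2\Gamma(f)$ and $\Gamma(e^{i\xi x})=|\xi|$. Hardy's inequality gives $\Gamma(f)\lesssim\|f'\|^2$.

\subsubsection*{Poisson averages} For $\zeta=x_0+id$ with $d>0$ let
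\[
k_\zeta(x)=\frac{id}{x-\bar\zeta},\qquad [f]_\zeta^2=\frac1{\pi d}\int|k_\zeta f|^2\,dx=(P_d*|f|^2)(x_0),
\]
where $P_d$ is the Poisson kernel. Then $\Gamma(k_\zeta)=|k_\zeta|^2/2d$. Harnack's inequality reads
\begin{equation}\label{harnack}
[f]^2_\zeta\lesssim\frac{|\zeta-\bar\zeta'|^2}{\Im\zeta\,\Im\zeta'}\,[f]^2_{\zeta'} .
\end{equation}

\subsubsection*{Known results} The flow is continuous in $L^2$, and it preserves $H^s$ regularity, the $L^2$ norm and the spectrum of $L_u$ \cite{IK,KLV}. For $u\in L^2$ the operator $L_u$ is self-adjoint on $H^1_+$, with essential spectrum $[0,\infty)$ \cite{KLV}. Its negative eigenvalues are simple, and the corresponding eigenfunctions satisfy $x\phi\in\C+H^1_+$; see \cite{Wu} and \cite[Theorem 3.1, Lemma 3.2]{FR}.

Let $X^*$ act as $i\partial_\xi$ on $\hat f|_{(0,\infty)}$, so that $X^*f=xf+\hat f(0+)/2\pi i$. G\'erard's formula \cite{G} states that for $u_0\in H^1$ and $\Im z>0$,
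\begin{equation}\label{gerard}
\Pi u(t,z)=\frac{\hat f(0+)}{2\pi i},\qquad f=(X^*-2tL_{u_0}-z)^{-1}\Pi u_0 .
\end{equation}

The following identity, together with a variant in Section~\ref{s:kernel}, eliminates the potential from the eigenvalue equation. For related nonvanishing results on the torus see \cite{GK}.

\begin{lemma}\label{l:basic}
Let $u\in L^2$, $\kappa>0$, $\gamma\in\C$ and $0\neq f\in\gamma+H^1_+$. Assume that $G=(D-u+\kappa)f$ belongs to $\kappa\gamma+L^2_-$. Then $f$ has no real zeros, and
\begin{equation}\label{basic}
\bar fG=\kappa|\gamma|^2+\tfrac12(D-|D|)|f|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{basic} lie in $\kappa|\gamma|^2+L^2_-$ and have the same imaginary part, so they agree. Suppose that $f(0)=0$, so that $f=o(|x|^{1/2})$. Integrate the real part of \eqref{basic} against $P_d$ and let $d\to0$. The left side tends to zero because $\|P_df\|\to0$. The right side is at least
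\[
\frac1{2\pi}\int|f|^2\frac{x^2-d^2}{(x^2+d^2)^2}\,dx,
\]
whose lower limit is at least $\frac1{2\pi}\int|f|^2x^{-2}dx>0$. This is a contradiction.
\end{proof}

\section{The Miura density and truncations}

The $L^1$ norm of $u$ does not control the form $\int u|f|^2$ on $H^{1/2}_+$. In this section we construct a larger density which does, and show that this control survives truncation. For $u\in L^2$ and $\kappa>-\inf\spec L_u$ set
\begin{equation}\label{miura}
m=(L_u+\kappa)^{-1}\Pi u,\qquad \Phi=1+m,\qquad \ee=\frac{\Gamma(m)+\kappa|m|^2}{|\Phi|^2}.
\end{equation}

\begin{lemma}\label{l:miura}
The function $\Phi$ has no zeros in the closed upper half-plane, and $\int\ee=\beta(\kappa)$. For $f,g\in H^1_+$ we have
\begin{equation}\label{form}
\Big|\int uf\bar g\Big|\le\|f\|_{u,\kappa}\Big(\int\ee|g|^2\Big)^{\frac12}+\|f\|\Big(\int\ee\,(\Gamma(g)+\kappa|g|^2)\Big)^{\frac12}.
\end{equation}
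If in addition $u\in L^1$ and $L_u\ge0$, then $\beta(\kappa)\le-\int u$ for all $\kappa>0$.
\end{lemma}

\begin{proof}
We have $(D-u+\kappa)\Phi=\kappa-\Pi_-(u\Phi)$, so by Lemma~\ref{l:basic} there are no real zeros. This applies to each potential $\theta u$, $0\le\theta\le1$. The argument principle then excludes interior zeros. By \eqref{basic}, for $b\in H^1_+$,
\[
\|\Phi b\|_{u,\kappa}^2=\int|\Phi|^2\Gamma(b)+\kappa\|b\|^2 .
\]
In the space $L^2\big(\frac{dxdy}{2\pi(x-y)^2}\big)\oplus L^2(\kappa\,dy)$ consider
\[
\delta f=\big(f(x)-f(y),\,f(y)\big),\qquad \vartheta=\Big(1-\frac{\Phi(x)}{\Phi(y)},\,\frac1{\Phi(y)}-1\Big),
\]
and let $\vartheta f$ denote the product with $f(y)$. Taking $b=f/\Phi$ and polarizing, we obtain
\[
\la(L_u+\kappa)f,g\ra=\la\delta f+\vartheta f,\delta g+\vartheta g\ra,\qquad \la(D+\kappa)f,g\ra=\la\delta f,\delta g\ra .
\]
Hence $-\int uf\bar g=\la\delta f+\vartheta f,\vartheta g\ra+\la\vartheta f,\delta g\ra$. For fixed $y$, the squared norms of $\vartheta$ and $\delta g$ are $\ee(y)$ and $(\Gamma(g)+\kappa|g|^2)(y)$. This gives \eqref{form}. Further, $\delta m+\vartheta m=-\vartheta$, so $\beta=\|m\|_{u,\kappa}^2=\int\ee$.

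For the last claim let $g_n=\frac1n\sum_{j=n+1}^{2n}k_{i2^j}$. Then $|g_n|\le1$, $g_n\to1$ pointwise, and $\la Dg_n,g_n\ra=O(1/n)$. Letting $n\to\infty$ in $\la L_u(m+g_n),m+g_n\ra\ge0$ gives
\[
0\le\la L_um,m\ra-2\beta-\int u\le-\beta-\int u .\qedhere
\]
\end{proof}

We say that $u$ is \emph{$(\kappa,\mu)$-controlled}, where $\mu\in L^1$, if $|u|\le\mu$, $L_u\ge-\kappa$, and
\begin{equation}\label{control}
\Big|\int uf\bar g\Big|^2\le\|f\|^2_{u,\lambda}\int\big(|g|^2+\lambda^{-1}\Gamma(g)\big)\mu\,dx\qquad\text{for }\lambda\ge2\kappa,\quad f,g\in H^1_+ .
\end{equation}
This notion is preserved by translations, by scaling, and by increasing $\kappa$ or $\mu$. By Lemma~\ref{l:miura} it holds with $\mu=|u|+C\ee$.

Fix a smooth function $0\le\eta\le1$ which equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. Let $\chi=\eta^2$.

\begin{lemma}\label{l:trunc}
Let $u\in C_0^\infty$ be $(\kappa,\mu)$-controlled. Let $s\ge2\kappa$, $k=k_{s+i/s}$, and assume that $\nu:=\int\mu|k|^2\le1$. Then $\chi(s(x-s))u$ is $(C_0s,\,C(\mu+\nu s|k|^4))$-controlled, with universal $C_0,C\geq1$.
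\end{lemma}

\begin{proof}
Translate and rescale so that $k=k_i$, the cutoff is $\chi(x)$, and $\kappa\le\frac12$. We first claim that for $f\in H^1_+$ and any Schwartz function $g$,
\begin{equation}\label{schw}
\Big|\int uf\bar g\Big|\lesssim\nu^{\frac12}\|f\|_{u,1}\int\la\xi\ra^{\frac12}|\widehat{(g/k)}(\xi)|\,d\xi .
\end{equation}
It suffices to consider $g=ke^{i\xi x}$. For $\xi\ge0$ we apply \eqref{control} directly. For $\xi<0$ we move the exponential to $f$, and use $\|e^{i|\xi|x}f\|_{u,1}^2=\|f\|^2_{u,1}+|\xi|\|f\|^2$.

Let $p$ be smooth, with $p=1$ on $(-\infty,0]$ and $p=0$ on $[\frac12,\infty)$. For $f\in H^1_+$ we split
\[
e^{ix}\eta f=f_1+f_2,\qquad f_2=p(D)(e^{ix}\eta f),\qquad f_1\in H^1_+ .
\]
Only the values of $\hat\eta$ on $(-\infty,-\frac12]$ contribute to $f_2$, and there $\hat\eta$ is smooth and rapidly decreasing. Thus $f\mapsto f_2$ is given by a Schwartz kernel, and every Schwartz seminorm of $f_2$ is $\lesssim\|\la x\ra^{-2}f\|$. By \eqref{schw},
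\[
\int\chi u|f|^2=\int u|f_1+f_2|^2\le\la Df_1,f_1\ra-\tfrac12\|f_1\|_{u,1}^2+C\|f\|^2 .
\]
Since $\Gamma(f)\ge0$ and $|D|\chi$ is bounded, we also have
\[
\la Df_1,f_1\ra=\int\chi\Re(\bar fDf)+O(\|f\|^2)=\int\chi\Gamma(f)+O(\|f\|^2)\le\la Df,f\ra+C\|f\|^2 .
\]
It follows that $L_{\chi u}\ge-C_0$, and that $\|f_1\|_{u,\lambda}\lesssim\|f\|_{\chi u,\lambda}$ for $\lambda\ge2C_0$.

Splitting $g\in H^1_+$ in the same way, we write
\[
\int\chi uf\bar g=\int uf_1\bar g_1+\int uf_1\bar g_2+\int uf_2\,\overline{e^{ix}\eta g}.
\]
For the first term we use \eqref{control} together with
\[
|g_1|^2+\lambda^{-1}\Gamma(g_1)\lesssim|g|^2+\lambda^{-1}\Gamma(g)+|k|^2\|k^2g\|^2 .
\]
For the second we use \eqref{schw}. The third is $\lesssim\|f\|(\int\mu|g|^2)^{1/2}$ by Cauchy-Schwarz. This proves \eqref{control} for $\chi u$.
\end{proof}

\section{The nonlinear kernel}\label{s:kernel}

By symmetry it is enough to estimate $\Pi u$ at $(t,x)=(\frac12,0)$. In this section and the next, $u\in C_0^\infty$ denotes the initial data, and $c(u)$ is the value of the projected solution at that point.

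Let $\mathcal S_+$ consist of those $f\in L^2_+$ whose Fourier transform agrees on $[0,\infty)$ with a Schwartz function. Let
\[
\psi_0(x)=\frac1{2\pi}\int_0^\infty e^{ix\xi-i\xi^2/2}\,d\xi .
\]
This is a Fresnel integral. It is bounded in the closed upper half-plane, $\psi_0'=O(\la x\ra)$, and $|\psi_0(x)|\to(2\pi)^{-1/2}$ as $x\to+\infty$.

\begin{lemma}\label{l:kernel}
There are functions $F\in1+\mathcal S_+$ and $\psi\in\alpha\psi_0+\mathcal S_+$, with $|\alpha|=1$, such that $(D-x-u)f=G$ for $f=F$ and for $f=\psi$, where respectively
\[
G=-x-c(u)-\Pi_-(uF),\qquad G=\frac1{2\pi i}-\Pi_-(u\psi).
\]
Set $U=2\Re c(u)$, and let $\ell=x+U$ for $f=F$, $\ell=0$ for $f=\psi$. Then
\begin{equation}\label{ident}
\Re(\bar fG)=-\tfrac12|D||f|^2-\ell .
\end{equation}
For two potentials $u_1,u_2$ we have
\begin{equation}\label{incr}
c(u_2)-c(u_1)=\int(u_2-u_1)F_1\bar\psi_2\,dx .
\end{equation}
\end{lemma}

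\begin{proof}
Let $A=X^*-L_u$. It maps $\C\psi_0+\mathcal S_+$ to $\mathcal S_+$. Integrating by parts in $\xi$, for $f_j\in\alpha_j\psi_0+\mathcal S_+$ we get
\begin{equation}\label{green}
\la Af_1,f_2\ra-\la f_1,Af_2\ra=\frac1{2\pi i}\big(\hat f_1(0)\overline{\hat f_2(0)}-\alpha_1\bar\alpha_2\big).
\end{equation}

Next, let $f\in\C+\C\psi_0+\mathcal S_+$ and assume that $G=(D-x-u)f$ is a polynomial minus $\Pi_-(uf)$. We claim that
\begin{equation}\label{liouville}
\overline{f(\bar z)}G(z)=\frac1{2\pi}\int\frac{|f(y)|^2}{(y-z)^2}\,dy-\ell(z),\qquad\Im z<0,
\end{equation}
for some real polynomial $\ell$. Indeed, the integral term has boundary values $\frac12(D-|D|)|f|^2$, with the same imaginary part as $\bar fG$. The difference has polynomial growth, so the claim follows by reflection and Liouville's theorem.

For $z\in i[0,1]$ and $h$ supported in an interval $I\supset\supp u$, define
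\[
\widehat{T_zh}(\xi)=i\,1_{\xi>0}\int_\xi^\infty e^{i(\sigma^2-\xi^2)/2+iz(\sigma-\xi)}\hat h(\sigma)\,d\sigma ,
\]
so that $(X^*-D-z)T_zh=\Pi h$. The kernel of $h\mapsto\widehat{T_zh}$ is $O(\la\xi\ra^{-1})$ and continuous in $z$. Hence $uT_z$ is a norm continuous family of compact operators on $L^2(I)$. Two integrations by parts and Hardy's inequality show that $T_z$ gains one derivative in the $H^n$ scale. Also $T_zh\in\mathcal S_+$ when $h$ is smooth.

We check that $1+uT_0$ is injective. If $h=-uT_0h$ then $h$ is smooth, and $f=T_0h\in\mathcal S_+$ solves $Af=0$. By \eqref{green}, $\hat f(0)=0$, so $f=O(|z|^{-2})$ and $G=-\Pi_-(uf)=O(|z|^{-1})$. Letting $z\to-i\infty$ in \eqref{liouville} gives first $\ell=0$ and then $\int|f|^2=0$. Thus $h=0$, and $1+uT_0$ is invertible.

Now let $F=1-T_0(1+uT_0)^{-1}u$, so that $A(1-F)=\Pi u$. Passing to the limit $z\to0$ in \eqref{gerard} gives $\widehat{(1-F)}(0)=2\pi i\,c(u)$. Likewise $\psi_0-T_0(1+uT_0)^{-1}(u\psi_0)$ is annihilated by $A$. By \eqref{green} its Fourier transform has modulus one at the origin, and we choose the multiple $\psi$ with $\hat\psi(0)=1$.

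The formulas for $G$ follow from the definition of $X^*$. Since $F=1+c(u)/z+O(|z|^{-2})$ and $\psi(iy)\to0$ as $y\to\infty$, letting $z\to-i\infty$ in \eqref{liouville} identifies $\ell$. Finally $A_2(F_1-F_2)=\Pi((u_2-u_1)F_1)$, and \eqref{green} gives \eqref{incr}.
\end{proof}

Multiply $(D-x-u)f=G$ by $|b|^2\bar f$ and use \eqref{ident}. For $b=k^2$, with $k=k_\zeta$ and $\zeta=x_0+id$, this yields the energy identity
\begin{equation}\label{energy}
\la L_u(k^2f),k^2f\ra=\int|f|^2\big(x|k|^4+\Gamma(k^2)\big)\,dx-\frac{\pi d}2\,\ell(x_0).
\end{equation}
Here $\Gamma(k^2)\le2|k|^2/d$. Its first use is to bound $G$.

\begin{lemma}\label{l:G}
Assume that $L_u\ge-\kappa$, and let $\Lambda=\kappa+|\zeta|+d^{-1}$. Then for $f\in\{F,\psi\}$,
\begin{equation}\label{Gbd}
|G(\bar\zeta)|^2\lesssim\Big(\Lambda+\frac1d\int|u||k_\zeta|^2\Big)\big(\Lambda[f]_\zeta^2+\ell(x_0)_-\big).
\end{equation}
\end{lemma}

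\begin{proof}
Let $g=k^2(2k-1)=k^3/\bar k\in H^1_+$. The Poisson formula for $G\bar k^2$ gives
\[
\la(L_u+\kappa)(k^2f),g\ra=\int Gk\bar k^3+O(d\Lambda[f]_\zeta)=\frac{\pi d}4G(\bar\zeta)+O(d\Lambda[f]_\zeta).
\]
By \eqref{energy}, $\|k^2f\|^2_{u,\kappa}\lesssim d(\Lambda[f]_\zeta^2+\ell(x_0)_-)$. Also $\|g\|^2_{u,\kappa}\lesssim d\Lambda+\int|u||k|^2$. We conclude by Cauchy-Schwarz for the nonnegative form of $L_u+\kappa$.
\end{proof}

\section{Universal bounds at the edge of the support}

We now consider potentials $u\in C_0^\infty$ which satisfy
\begin{equation}\label{edge}
\supp u\subset(-\infty,s],\qquad L_u\ge-C_0s,\qquad\int|u||k_{s+i/s}|^2\le\epsilon_0,\qquad s\ge\epsilon_0^{-\frac12}.
\end{equation}
Here $\epsilon_0$ is a small universal constant, fixed in the next proof. No bound is imposed on $\|u\|_{L^1}$. Note that \eqref{edge} remains true if $s$ is increased.

\begin{lemma}\label{l:edge}
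Assume \eqref{edge}. Then for $x\ge s$ and $x^{-1}\le d\le x$,
\begin{equation}\label{edgebd}
[\psi]_{x+id}^2\lesssim1,\qquad[F]_{x+id}^2+dU_-\lesssim d\,(x+U_+).
\end{equation}
\end{lemma}

\begin{proof}
We may take $x=s$ and, by \eqref{harnack}, $sd\ge1/\epsilon_0$. Until $\epsilon_0$ is chosen, constants do not depend on it. For $f\in\{F,\psi\}$ set
\[
N^2=[f]_{s+id}^2+s^{-1}\ell(0)_-,\qquad B=(\epsilon_0sd)^{\frac12}\ge1.
\]

\emph{Step 1: bounds for $G$.} The function $G$ is holomorphic off $\supp u$, and equals $(D-z)f$ in the upper half-plane. Let $\zeta=x_0+iy$ with $s\le x_0\le s+5d$, and put $\Delta=d/y+y/d$. In \eqref{Gbd} we have $\Lambda\lesssim s\Delta$ and $[f]_\zeta^2\lesssim\Delta[f]^2_{s+id}$. Since $|k_{s+id}|\le sd|k_{s+i/s}|$, we also have $y^{-1}\int|u||k_\zeta|^2\lesssim\Delta\epsilon_0s^2d$. Therefore
\[
|G(\bar\zeta)|\lesssim sBN\Delta^{\frac32}.
\]
The same bound holds for $G(\zeta)$, because $|f(\zeta)|+y|f'(\zeta)|\lesssim[f]_\zeta$. The function $|G|^{1/2}$ is subharmonic and $\Delta^{3/4}$ is locally integrable, so the singularity at $y=0$ can be removed. With Cauchy's estimate we arrive at
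\[
(|G|+d|G'|)(x-i\tau)\lesssim sBN(1+\tau/d)^{\frac32},\qquad s+d\le x\le s+4d,\quad\tau\ge0 .
\]

\emph{Step 2: the structure of $f$.} For $x>s$ we have $(D-x)f=G$. Hence
\[
f=ae^{ix^2/2}+r,\qquad r(x)=-\int_0^\infty e^{-x\tau+i\tau^2/2}G(x-i\tau)\,d\tau ,
\]
since $r$ solves the same equation. Letting $x\to\infty$ shows that $a=0$ for $F$, and $|a|=(2\pi)^{-1/2}$ for $\psi$. Step 1 gives $|r'|\lesssim BN/d$ on $[s+d,s+4d]$.

\emph{Step 3: a positive commutator.} Let $\varphi=\varphi_0^2((x-s)/d)$, where $\varphi_0\neq0$ is a fixed real bump function supported in $[1,4]$. Set $Y^2=d^{-1}\int\varphi|r|^2$. On $\supp\varphi$ we have
\[
\bar fG=\bar aD(e^{-ix^2/2}r)+\bar rDr-x|r|^2,
\]
and so
\[
\Re\int\varphi\bar fG\le CY+CBNY-sdY^2 .
\]
On the other hand, $|D|\varphi<0$ wherever $\varphi=0$, and $|D|\varphi\approx-d(x-s)^{-2}$ at infinity. Thus $-|D|\varphi\ge\delta_1d^{-1}|k_{s+id}|^2-Cd^{-1}\varphi$ for some $\delta_1>0$. Integrating \eqref{ident} against $\varphi$, we get
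\[
\delta_1[f]^2_{s+id}+sdY^2\le C(1+Y^2+BNY)+\int\ell\varphi .
\]
Since $B^2=\epsilon_0sd$ and $sd\ge1/\epsilon_0$, the terms with $Y$ can be absorbed, leaving
\[
\delta_1[f]^2_{s+id}\le C+C\epsilon_0N^2+\int\ell\varphi .
\]
For $f=F$ the last integral equals $d\,(U+O(s))\int\varphi_0^2$. Choosing $\epsilon_0$ small, we obtain \eqref{edgebd}.
\end{proof}

Next we use the ellipticity of the equation far to the left. This also removes $U$ from \eqref{edgebd}.

\begin{lemma}\label{l:left}
Assume \eqref{edge}. Then $|U|\lesssim s$ and, for a universal $C_1$,
\[
[F]_{x+i/x}\lesssim1\quad(x\ge s),\qquad[\psi]_{-R+i/R}\lesssim R^{-1}\quad(R\ge C_1s).
\]
\end{lemma}

\begin{proof}
Let $R\ge C_1s$, $C_1/R\le y\le1$ and $x_0\in J=[-2R,-R/2]$. If $C_1\geq 4C_0$, then \eqref{energy} and $L_u\ge-C_0s$ give
\begin{equation}\label{ell}
\frac R4\int|f|^2|k_{x_0+iy}|^4+\frac{\pi y}2\ell(x_0)\le3\pi[f]^2_{x_0+iy}.
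\end{equation}
Multiply by $(Ry)^{-1}P_y(x_0+R)$ and integrate over $J$. As $P_y*P_y\le2P_y$, we obtain
\[
\int_J|f|^2P_y(x+R)\,dx\lesssim\frac1{Ry}[f]^2_{-R+iy}+\frac{\ell(-2R)_-}R .
\]
Outside $J$ we have $P_y(x+R)\lesssim y/(x^2+R^2)$. Thus for $C_1$ large,
\begin{equation}\label{ell2}
[f]^2_{-R+iy}\lesssim yN_R+\frac{\ell(-2R)_-}R,\qquad N_R:=\int\frac{|f|^2}{x^2+R^2}\,dx .
\end{equation}
By \eqref{edgebd} with $x=d=R\ge s$, we have $N_R\lesssim R^{-1}$ for $\psi$ and $N_R\lesssim R+U_+$ for $F$. The bound for $\psi$ follows by taking $y=C_1/R$.

By \eqref{edgebd} it remains to show that $U\lesssim s$, and we may assume that $U\ge s$. Then \eqref{edgebd} and \eqref{ell2} give $[F]^2_{x+i/|x|}\lesssim U/s$ for $|x|\ge C_1s$. Also $\int_{|x|\le C_1s}|F|^2\lesssim s^2N_s\lesssim s^2U$. This improves the bound for $N_R$ to
\[
N_R\lesssim U\Big(\frac{s^2}{R^2}+\frac1{sR}\Big).
\]
Now \eqref{ell} and \eqref{ell2}, with $y=1$ and $x_0=-R$, give $U-R\lesssim N_R+1$. We conclude by taking $R$ to be a large multiple of $s$.
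\end{proof}

\section{The dispersive bound}

We first estimate the contribution to \eqref{incr} of a single wavelength.

\begin{lemma}\label{l:cell}
Let $u_1,u_2\in C_0^\infty$ be $(\kappa,\mu)$-controlled. Let $\zeta=x_0+i/\lambda$, with $\lambda\ge1$ and $\kappa+|x_0|+|U_1|\lesssim\lambda$, and set $\nu=\int\mu|k_\zeta|^2$. Let $\theta$ be real, supported in $\{|x-x_0|\lesssim\lambda^{-1}\}$, with $|\theta^{(n)}|\lesssim_n\lambda^n$. Then
\[
\Big|\int\theta(u_2-u_1)F_1\bar\psi_2\Big|\lesssim\min(\nu,\nu^{\frac12})\,(1+[F_1]_\zeta)\,[\psi_2]_\zeta .
\]
\end{lemma}

\begin{proof}
Translate and rescale so that $\zeta=i$. Then $\kappa\lesssim1$, and the equations become $(D-w-u_j)f=G$, where $w$ is affine and $|w|\lesssim\la x\ra$. Let $N_1=1+[F_1]_i$ and $N_2=[\psi_2]_i$.

Write $\theta=\theta_++\bar\theta_+$, where $\theta_+$ is Schwartz with spectrum in $[-1,\infty)$. Then $\theta=b\bar b_*+b_*\bar b$, where
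\[
b=e^{ix}(x-i)^6\theta_+,\qquad b_*=e^{ix}(x+i)^{-6}
\]
have nonnegative spectrum. So it suffices to estimate $\la(u_2-u_1)f_1,f_2\ra$, where $f_1=b_1F_1$, $f_2=b_2\psi_2$ and $b_j\in\{b,b_*\}$.

Fix $K\approx1$ with $K\ge1+2\kappa$, and let $g_j=(L_{u_j}+K)f_j$. Clearly $\|f_j\|\lesssim N_j$. We claim that
\begin{equation}\label{gj}
\|\hat g_j\|_{H^1(0,\infty)}\lesssim(1+\nu)^{\frac12}N_j .
\end{equation}
Indeed $g_j=\big((w+K)b_j+Db_j\big)f+\Pi(b_jG)$, with $f=F_1$ or $\psi_2$. The first term is $O(N_j)$ in $\la x\ra^{-1}L^2$. For the second, \eqref{Gbd} and \eqref{harnack} give
\[
|G(\bar z)|\lesssim(1+\nu)^{\frac12}N_j\big(\la z\ra^2/\Im z\big)^{\frac32}.
\]
Hence $(x-i)^{-4}G$, which has nonpositive spectrum, is $O((1+\nu)^{1/2}N_j)$ in $H^{-2}$. The Fourier transform of $(x-i)^4b_j$ and its first derivative lie in $\la\xi\ra^{-n}L^2$ for every $n$. Convolving the two Fourier transforms and using Cauchy-Schwarz proves \eqref{gj}.

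With $R_j=(L_{u_j}+K)^{-1}$ we have
\[
\la(u_2-u_1)f_1,f_2\ra=\la g_1,f_2\ra-\la f_1,g_2\ra=\la(R_2-R_1)g_1,g_2\ra .
\]
The middle expression gives the desired bound when $\nu\ge1$. For $\nu\le1$ let $R_0=(D+K)^{-1}$ and $h_j=R_0g_j$. By \eqref{gj}, $(x+i)h_j$ is $O(N_j)$ in $\C+H^1$. Hence $|h_j|^2+\Gamma(h_j)\lesssim N_j^2\la x\ra^{-2}$. The resolvent identity gives
\[
\la(R_j-R_0)g_1,g_2\ra=\la u_jh_1,h_2\ra+\la R_j\Pi(u_jh_1),\Pi(u_jh_2)\ra .
\]
The first term is $O(\nu N_1N_2)$ since $|u_j|\le\mu$. So is the second, since \eqref{control} implies by duality that $\|R_j^{1/2}\Pi(u_jh_l)\|\lesssim\nu^{1/2}N_l$.
\end{proof}

\begin{proposition}\label{p:main}
Let $u\in C_0^\infty$ be $(\kappa,\mu)$-controlled, and set $M=\int\mu$, $M_+=\int\la x_-\ra^{-1}\mu$. Then $|c(u)|\lesssim(1+\kappa)M$. If $\kappa+M_+\lesssim1$, then also $|c(u)|\lesssim M_+$.
\end{proposition}

\begin{proof}
For $j\ge1$ let
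\[
s_j=\sqrt j,\qquad\zeta_j=s_j+i/s_j,\qquad\mu_j=\int\mu|k_{\zeta_j}|^2,\qquad u_j=\chi(s_j(x-s_j))u .
\]
The points $s_j$ are spaced at distance $\approx1/s_j$, and $\sum_j|k_{\zeta_j}|^2\lesssim\la x_-\ra^{-1}$. Hence $\sum\mu_j\lesssim M_+$.

Call $j$ \emph{good} if $\mu_j\le\epsilon_0$. There are $O(M_+)$ bad indices. We can therefore choose a good index $j_0\approx1+\kappa^2+M_+$ which exceeds $4\kappa^2$, $1/\epsilon_0$, and the number of bad indices. For good $j\ge j_0$, Lemma~\ref{l:trunc} applies, and $u_j$ satisfies \eqref{edge} with $s=s_j$. Also $u_j=u$ for large $j$.

\emph{The increments.} Let $j_0\le l<j$ be consecutive good indices, so that $j\le2l$. Put $S=\sum_{n=l}^j\mu_n$. We apply \eqref{incr} to $u_l$ and $u_j$, and split the integral with a partition of unity adapted to the points $s_n$, $l\le n\le j$.

Both potentials are $(C_0s_j,\mu')$-controlled, where $\mu'$ is $C\mu$ plus a density of mass $O(\mu_l+\mu_j)$. So the numbers $\nu_n=\int\mu'|k_{\zeta_n}|^2$ satisfy $\sum_{n=l}^j\nu_n\lesssim S$. Lemma~\ref{l:left} gives $|U_l|\lesssim s_l$ and $[F_l]_{\zeta_n}\lesssim1$. Lemma~\ref{l:edge}, with $d=(j-l)/s_j$, gives
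\[
\sum_{n=l}^j[\psi_j]^2_{\zeta_n}\lesssim(j-l)[\psi_j]^2_{s_j+id}\lesssim j-l .
\]
By Lemma~\ref{l:cell} and Cauchy-Schwarz,
\[
|c(u_j)-c(u_l)|\lesssim\min(S,S^{\frac12})\,(j-l)^{\frac12}\lesssim S .
\]
In the last step, either $j=l+1$, or the intermediate indices are bad and $j-l\lesssim S$. Summing up, $|c(u)-c(u_{j_0})|\lesssim M_+$.

\emph{The first layer.} Let $s=s_{j_0}$, and let $\mu'$ be the density from Lemma~\ref{l:trunc} for $u_{j_0}$. Comparing with the zero potential, for which $F=1$, we have $c(u_{j_0})=\int u_{j_0}\bar\psi_{j_0}$.

Cover $(-\infty,s]$ by intervals with centers $x_n$ and lengths $\approx1/\lambda_n$, where $\lambda_n=\max(s,|x_n|)$. Let $z_n=x_n+i/\lambda_n$ and $\nu_n=\int\mu'|k_{z_n}|^2$. By Lemmas~\ref{l:cell} and \ref{l:left}, the intervals with $x_n\le-C_1s$ contribute
\[
\lesssim\sum\frac{\nu_n}{|x_n|}\lesssim\int\la x\ra^{-1}\mu'\lesssim M_+ .
\]
There remain $O(s^2)$ intervals. For these $T:=\sum\nu_n\lesssim\min(M,sM_+)$, and Lemma~\ref{l:edge} gives
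\[
\sum[\psi_{j_0}]^2_{z_n}\lesssim s^2[\psi_{j_0}]^2_{s+is}\lesssim s^2 .
\]
So they contribute $\lesssim s\min(T,T^{1/2})$. Since $s\approx1+\kappa+M_+^{1/2}$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:gen}]
By the symmetry $u\to u(-t,-x)$ we may take $t>0$. Assume first that $u_0\in C_0^\infty$, and let $\mu=|u_0|+C\ee$. We apply Proposition~\ref{p:main} to $\lambda u_0(x+\lambda\,\cdot)$ with $\lambda=\sqrt{2t}$, which replaces $\kappa$ by $\lambda\kappa$. This gives
\[
|\Pi u(t,x)|\lesssim(t^{-\frac12}+\kappa)\int\mu\lesssim(t^{-\frac12}+\kappa)\big(\|u_0\|_{L^1}+\beta(\kappa)\big).
\]
If $\kappa t^{1/2}+\int\mu\lesssim1$, it also gives
\begin{equation}\label{weighted}
|\Pi u(t,x)|\lesssim t^{-\frac12}\int\la(x-y)_+t^{-\frac12}\ra^{-1}\mu(y)\,dy .
\end{equation}
In general we approximate $u_0$ in $L^1\cap L^2$. The condition on $\kappa$ is open, $m$ converges in $H^1$, and so $\mu$ converges in $L^1$. The solutions converge in $L^2$, so both bounds pass to the limit for almost every $x$. This proves Theorem~\ref{t:gen}.

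If $L_{u_0}\ge0$, then $\beta(\kappa)\le\|u_0\|_{L^1}$ by Lemma~\ref{l:miura}. Letting $\kappa\to0$ gives Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:IT}]
If $f\in H^1_+$ and $f(i)=0$, then the Cayley transform and Sobolev's inequality on the circle give
\[
\int|u_0||f|^2\le\epsilon\|\la x\ra^{-\frac12}f\|_{L^4}^2\lesssim\epsilon\la Df,f\ra .
\]
So there is at most one negative eigenvalue.

Let $\kappa=t^{-1/2}$. For $\kappa'\ge\kappa$, the operator $f\mapsto(D+\kappa')^{-1}\Pi(u_0f)$ has norm $\lesssim\epsilon\log(2/\kappa)$ on $L^\infty$. In our range of times this is at most $\frac13$. Hence $\inf\spec L_{u_0}>-\kappa$, $|m|\le\frac12$ and $\beta(\kappa)\lesssim\epsilon$.

Further, $\hat m=\hat h/(\xi+\kappa)$ for $\xi>0$, where $h=u_0\Phi$ and $\|\hat h\|_{H^1}\lesssim\epsilon$. So $n=X^*m=xm+a$ satisfies
\[
\|m\|^2+\kappa|a|^2\lesssim\epsilon^2\kappa^{-1},\qquad\int\big(\Gamma(n)+\kappa|n|^2\big)\lesssim\epsilon^2\kappa^{-2}.
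\]
From $y(m(x)-m(y))=n(x)-n(y)-(x-y)m(x)$ we get
\[
y^2\ee(y)\lesssim(\Gamma(n)+\kappa|n|^2)(y)+\epsilon^2\kappa^{-1}.
\]
Thus $\int_{|y|>R}\mu\lesssim\epsilon(\la\kappa R\ra^{-1}+\la R\ra^{-1/2})$, and the conclusion follows from \eqref{weighted}.
\end{proof}

\section{Adding and removing solitons}

Here we prove Theorem~\ref{t:sol}. Let $w\in L^2$, $\kappa>-\inf\spec L_w$ and $y\in\R$. Let $m,\Phi$ be as in \eqref{miura} for the potential $w$, and let $G=(D-w+\kappa)\Phi$. Define
\[
E=x-y+\frac i\kappa\Big(\frac12+\Pi(|\Phi|^2-1)\Big),\qquad\mathcal A(w,y)=w+2\Re\frac{iE'}E .
\]
By \eqref{basic} we have
\begin{equation}\label{E}
\Im E=\frac{|\Phi|^2}{2\kappa},\qquad E'=\frac{\Phi\bar G}\kappa .
\end{equation}
Thus $E'/E\in L^2_+$, and $\mathcal A$ is continuous with values in $L^2$. Note that $\mathcal A(0,y)=Q_\kappa(x-y)$.

\begin{lemma}\label{l:add}
If $w(t)$ solves \eqref{bo}, then so does $\mathcal A(w(t),y+2\kappa t)$.
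\end{lemma}

\begin{proof}
By continuity we may assume that $w$ lies in all Sobolev spaces. With $v=\Pi w$, set
\[
B_+=\partial_t-i\partial_x^2+2\kappa\partial_x-2v',\qquad B_-=B_++2w'.
\]
Equation \eqref{bo} is equivalent to the Lax relation $B_-(D-w+\kappa)=(D-w+\kappa)B_+$. Apply it to $\Phi$. Since $B_+\Phi\in H^1_+$ and $B_-G\in L^2_-$, we get $(L_w+\kappa)B_+\Phi=0$. Therefore $B_+\Phi=B_-G=0$.

These two equations give $(\Phi\bar G)_t=\partial_x\big(i(\Phi'\bar G-\Phi\bar G')-2\kappa\Phi\bar G\big)$. We integrate in $x$, using $E_t\to-2\kappa$ at infinity, to obtain
\[
\kappa E_t=i(\Phi'\bar G-\Phi\bar G')-2\kappa\Phi\bar G .
\]
Consequently $iE_t-E''+2iwE'=-2i|G|^2/\kappa$. Substituting $u=\mathcal A(w,y+2\kappa t)$ in the left side of \eqref{bo} gives
\[
2\partial_x\Big(\Re\frac{iE_t-E''+2iwE'}E+\frac{|E'|^2}{|E|^2}\Big),
\]
which vanishes by \eqref{E}.
\end{proof}

\begin{lemma}\label{l:remove}
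Let $u\in L^1\cap L^2$, and let $\phi$ be a normalized eigenfunction for the lowest eigenvalue $-\kappa<0$ of $L_u$. Then $u=\mathcal A(w,y)$ for some $y\in\R$ and $w\in L^1\cap L^2$, where $L_w$ is unitarily equivalent to $L_u|_{\phi^\perp}$.
\end{lemma}

\begin{proof}
Let $Z=(D-u+\kappa)\phi=-\Pi_-(u\phi)$ and $a=\Pi|\phi|^2$. From $x\phi\in\C+H^1_+$ we get $xZ\in\C+L^2_-$ and $xa\in\frac i{2\pi}+H^1_+$. By Lemma~\ref{l:basic}, $Da=-\phi\bar Z$, and $\Re a>0$ in the closed upper half-plane.

Set $E=i/(2\pi a)$. Then $E/(x+i)\in1+H^1_+$ has no zeros, and $iE'/E=-\phi\bar Z/a$. So $(x+i)E'/E\in\C+L^2_+$. The constant is $1$, because $\log(E/(x+i))$ is bounded. It follows that
\[
w:=u-2\Re\frac{iE'}E=u+\frac{\phi\bar Z}a+\frac{\bar\phi Z}{\bar a}\in L^1\cap L^2 .
\]

For $f\in L^2_+$ let $b=\Pi(f\bar\phi)$ and $Jf=f-\phi b/a$, so that $J\phi=0$. If $f\perp\phi$, then $xb=\Pi(xf\bar\phi)$. Hence $b/a\in L^2_+$, and $b/a\in H^1_+$ if $f\in H^1_+$. Using $2\Re a=|\phi|^2$,
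\[
\|Jf\|^2=\|f\|^2-2\Re\int a|b/a|^2+\int|\phi|^2|b/a|^2=\|f\|^2 .
\]
If $J^*g=0$, then $g=\phi h$ with $h=\Pi(g\bar\phi/\bar a)=h+\Pi(ha/\bar a)$. So $ha\in L^2_+\cap L^2_-$, and $g=0$. Thus $J:\phi^\perp\to L^2_+$ is unitary.

Now let $f\in H^1_+\cap\phi^\perp$ and $g=(L_u+\kappa)f$. Then $Db=\Pi(g\bar\phi)-f\bar Z$, and substitution gives
\[
(D-w+\kappa)Jf=Jg-\Pi_-(uf)-Z\,\Pi_-(f\bar\phi)/\bar a .
\]
The last two terms lie in $L^2_-$, so $L_wJ=JL_u$ on $\phi^\perp$. As both operators are self-adjoint, they are unitarily equivalent. In particular $\kappa>-\inf\spec L_w$.

Finally, $(D-w+\kappa)(\phi/a)=-Z/\bar a\in\C+L^2_-$. This forces $\phi/a=\gamma\Phi$ and $-Z/\bar a=\gamma G$ for a constant $\gamma$. Then $2\pi E'=|\gamma|^2\Phi\bar G$, and $E\sim x$ gives $|\gamma|^2=2\pi/\kappa$. So $E$ satisfies \eqref{E}, which determines it up to the real constant $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sol}]
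Constants now depend on $u_0$. We use induction on $N$, starting from Theorem~\ref{t:main}. By Theorem~\ref{t:gen} it suffices to consider large $|t|$.

By the last two lemmas, $u(t)=\mathcal A(w(t),y_1+2\kappa t)$ with $\kappa=\kappa_1$, and the induction hypothesis applies to $w$. Thus, with $\delta=|t|^{-1/2}$,
\[
v:=\Pi w=q+r,\qquad q=\sum_{j=2}^N\frac i{x-p_j},\qquad p_j=y_j+2\kappa_jt-\frac i{2\kappa_j},
\]
where $\|r\|_{L^\infty}\lesssim\delta$ and $\|r\|\lesssim1$. Let $\omega=\delta+\sum_{j\ge2}|x-p_j|^{-1}$.

We split $m=m_0+m_1+m_2$, where
\[
m_0=(L_{2\Re q}+\kappa)^{-1}q,\qquad m_1=(D+\kappa)^{-1}r,\qquad m_2=(L_w+\kappa)^{-1}\Pi(wm_1+2m_0\Re r).
\]
For large $|t|$ we have $L_{2\Re q}+\kappa\gtrsim1$. This operator preserves the span of the functions $(x-p_j)^{-1}$, $j\geq2$, as the double poles cancel. These functions are almost orthogonal, so $m_0$ is a combination of them with bounded coefficients. Next, $m_1(x)=\int_0^\infty e^{-\kappa\tau}r(x+i\tau)\,d\tau$, so $\|m_1\|_{W^{1,\infty}}\lesssim\delta$ and $\|m_1\|_{H^1}\lesssim1$. Then $\|m_2\|_{H^1}\lesssim\delta$.

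These bounds give $\||m|^2-|m_0|^2\|_{H^1}\lesssim\delta$ and
\[
|m|+\Gamma(m)^{\frac12}+\big|\Pi|m|^2\big|\lesssim\omega .
\]
Further, $\bar G=\kappa-v-v\bar m+[\Pi_-,\bar m]v$, and the commutator is bounded pointwise by $C\|v\|\Gamma(m)^{1/2}$. Hence $|\bar G-\kappa|\lesssim\omega$. With $p_1$ defined like the other $p_j$, we conclude that
\[
|E-(x-p_1)|+|E'-1|\lesssim\omega .
\]
Since $|p_j-p_1|\gtrsim|t|$ for $j\ge2$, we have $\omega\lesssim\delta|x-p_1|$. Therefore $E'/E=(x-p_1)^{-1}+O(\delta)$, and $\Pi u=v+iE'/E$ has the required form.
\end{proof}

\section{Optimality}

Let $u_0\in C_0^\infty$, and let $\sigma$ be the spectral measure of $L_{u_0}$ for the vector $\Pi u_0$. By \cite[Theorems 1.1 and 2.1]{GGM}, as $t\to+\infty$ the solution is asymptotic in $L^2$ to a finite sum of solitons plus a linear wave $e^{t\partial_x|D|}u_\infty$. The profile is given by a distorted Fourier transform of $\Pi u_0$, so that $d\sigma=|\hat u_\infty|^2d\lambda/2\pi$ on $(0,\infty)$.

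For a compact interval $I\subset(0,\infty)$, the squared $L^2$ norm of $u$ on $\{-x/2t\in I\}$ therefore tends to $2\sigma(I)$. Solitons do not contribute in this region. Hence for any finite sum of solitons $Q$,
\begin{equation}\label{lower}
\liminf_{t\to\infty}t\|(u-Q)(t)\|_{L^\infty}^2\ge\sigma(I)/|I| .
\end{equation}
We compute $\sigma$ from
\[
h(z):=\int u_0+\int\frac{d\sigma(\lambda)}{\lambda-z}=\int u_0\Phi,\qquad\Phi=1+(D-z)^{-1}\Pi(u_0\Phi).
\]

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
a) Take $0\le V\in C_0^\infty$ with $\int V=M/2$. Let $W=\int_{-\infty}^xV$ and $u_0=-V(1+\cos(nx-W))$. For $\Im z>0$,
\[
(D-z)^{-1}\Pi g=i\int_{-\infty}^xe^{iz(x-y)}g(y)\,dy+(|D|+z)^{-1}\Pi_-g .
\]
Near $z=n$ this is a Volterra operator plus an operator of norm $O(1/n)$. So for large $n$ the equation for $\Phi$ is uniquely solvable in $L^2(\supp V)$ up to the real axis. Thus $\sigma$ has the continuous density $\pi^{-1}\Im h$ near $n$.

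At $z=n$ write $\Phi=1+e^{inx}a_n$. Then
\[
a_n=i\int_{-\infty}^xu_0(e^{-iny}+a_n)\,dy+O_{L^2}(1/n).
\]
By compactness, $a_n$ converges in $L^2(\supp V)$ to the solution of $a'=-\frac i2Ve^{-iW}-iVa$, $a(-\infty)=0$. This is $a=-\frac i2We^{-iW}$. Hence $\Im h(n)\to\frac14\int VW=M^2/32$, and we apply \eqref{lower}.

b) Take $0\le V\in C_0^\infty$ with $\int V=1$. Consider first the single bump $u_0=\alpha\delta^{-1}V(x/\delta)$, where $\delta=e^{-2\pi/\alpha}$ and $\alpha\to0$. For fixed nonreal $z$, the kernel of $(D-z)^{-1}\Pi$ is
\[
\frac1{2\pi}\big(g_0(x)-\log(-z)\big)+o(1)\quad(x\to0),\qquad g_0(x)=-\log|x|-\gamma_E+\frac{i\pi}2\operatorname{sgn}x,
\]
with $\gamma_E$ Euler's constant. So $p(x)=\alpha\Phi(\delta x)$ satisfies $h=\int Vp$ and, on $\supp V$,
\[
p=h+\frac\alpha{2\pi}\Big(2\pi-h\log(-z)+g_0*(Vp)+o(\|p\|_{L^\infty(\supp V)})\Big).
\]
This first gives $p=h+O(\alpha(1+|h|))$. Integrating against $V$ then shows that
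\[
h(z)\to\frac{2\pi}{\log(-z)-\tau},\qquad\tau=\la g_0*V,V\ra\in\R .
\]
The limit has positive imaginary part at $z=\lambda+i0$, $\lambda>0$. Hence $\sigma((1,2))\ge c_0>0$ for all small $\alpha$.

Now add $n$ translates of this bump, and let their mutual distances tend to infinity. Then $(L_{u_0}-z)^{-1}\Pi u_0$ differs by $o(1)$ in $H^1$ from the sum of the corresponding translates. So $h$ tends to $n$ times its value for one bump, and eventually $\sigma([1,2])\ge nc_0/2$, while $\|u_0\|_{L^1}=n\alpha$. We choose $n$ large, then $\alpha$ small, and apply \eqref{lower}. A final rescaling makes the $L^2$ norm small, without changing the $L^1$ norm or the lower limit.
\end{proof}

\end{document}
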